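\documentclass[11pt,a4paper]{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,thmtools,thm-restate}
\usepackage[DIV=10]{typearea}
\usepackage[ruled,vlined,linesnumbered]{algorithm2e}
\usepackage[colorlinks]{hyperref}
\DontPrintSemicolon

\declaretheorem[numberwithin=section]{theorem}
\declaretheorem[numberlike=theorem]{lemma}
\declaretheorem[numberlike=theorem]{definition}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Ot}{\tilde O}
\DeclareMathOperator{\poly}{poly}

\title{The Laplacian Paradigm for Parallel Stable Matching}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
In this paper, we show that a stable matching among $n$ agents with $m$ acceptable pairs can be found deterministically in $\Ot(\min\{\sqrt n,m^{1/3}\})$ parallel time with polynomially many processors. This improves on the $\Ot(\sqrt m)$ bound of Feder, Megiddo, and Plotkin from 1994, which is linear in $n$ for complete preference lists. Our bound also holds for the man-optimal matching, for stable roommates, and for the lexicographically first maximal matching. Further, we evaluate comparator circuits with $m$ gates in $\Ot(m^{1/3})$ time. The algorithm follows the scheme of Laplacian-based flow algorithms: it stops an interior point method early, rounds, and augments. To make an augmentation cheap, we maintain an Eulerian partition that respects the preferences.
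\end{abstract}

\newpage
\tableofcontents
\newpage

\section{Introduction}
Stable matching has been known to be easy for sequential algorithms since the work of Gale and Shapley~\cite{GS62}, but little is known about solving it in parallel. Let us first recall the problem. An instance is a simple graph with $n$ vertices, the \emph{agents}, and $m$ edges, the \emph{acceptable pairs}. Each agent ranks its neighbors in a strict order, and prefers any of them to being unmatched. An edge \emph{blocks} a matching if both endpoints strictly prefer each other to what the matching gives them. A matching is \emph{stable} if no edge blocks it. In the \emph{stable marriage} problem the graph is bipartite, with sides called men and women. Here a stable matching always exists, and one of them, the \emph{man-optimal} matching, is best for all men simultaneously. In the \emph{stable roommates} problem the graph is arbitrary, and there may be no solution~\cite{Irv85}.

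Feder, Megiddo, and Plotkin~\cite{FMP00} showed in 1994 how to find a stable matching in $\Ot(\sqrt m)$ time with polynomially many processors.\footnote{The notation $\Ot(\cdot)$ hides factors polylogarithmic in the input size. The model is described in \autoref{sc:model}.} To the best of our knowledge this is still the best bound. In particular, no algorithm with time $n^{1-\Omega(1)}$ was known for complete preference lists.

The term $\sqrt m$ is the iteration count of a standard interior point method. For flow problems, the Laplacian paradigm has overcome this count. The deterministic flow algorithms of Forster and de Vos~\cite{FdV23}, which implement the methods of~\cite{Mad16,CMSV17} in the congested clique, consist of three parts. A sequence of Laplacian solves gives a fractional flow with small error. Eulerian partitions, obtained by pairing the edges at each vertex, are used to make this flow integral. Augmenting paths then remove the remaining error. We carry this scheme over to stable matching, and obtain the following result.

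\begin{restatable}{theorem}{ThmMarriage}\label{thm:marriage}
There is a deterministic parallel algorithm that computes the man-optimal stable matching of a stable marriage instance in $\Ot(\min\{\sqrt n,m^{1/3}\})$ time with polynomially many processors.
\end{restatable}

For complete lists, the time drops from $\Ot(n)$ to $\Ot(\sqrt n)$. For lists of bounded length, it drops from $\Ot(\sqrt n)$ to $\Ot(n^{1/3})$.

The algorithm produces a description of all stable matchings, which lets us handle general graphs too. A special case is the \emph{lexicographically first maximal matching}, i.e., the output of the greedy algorithm for a given order of the edges.

\begin{restatable}{theorem}{ThmRoommates}\label{thm:roommates}
There is a deterministic parallel algorithm that, given a stable roommates instance, finds a stable matching or reports that none exists, in $\Ot(\min\{\sqrt n,m^{1/3}\})$ time with polynomially many processors. The same bounds hold for computing the lexicographically first maximal matching.
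\end{restatable}

A \emph{comparator circuit} is a Boolean circuit whose gates map $(a,b)$ to $(a\vee b,a\wedge b)$, and in which every input and every gate output is used at most once.

\begin{restatable}{theorem}{ThmCircuit}\label{thm:circuit}
A comparator circuit with $m$ gates can be evaluated deterministically in $\Ot(m^{1/3})$ time with polynomially many processors.
\end{restatable}

Our rounding routine on its own gives an approximate solution, which takes polylogarithmic time for $\epsilon\geq 1/\poly\log n$.

\begin{restatable}{theorem}{ThmApprox}\label{thm:approx}
Given a stable marriage instance and $\epsilon\in(0,1)$, we can find a set of at most $\epsilon n$ agents and a stable matching of the instance without these agents, deterministically in $\Ot(1/\epsilon)$ time with polynomially many processors.
\end{restatable}

We have not optimized the logarithmic factors or the number of processors, and the algorithms are not work-efficient.

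\subsection{Comparison to Related Work}

\paragraph{Exact Parallel Algorithms}
Subramanian~\cite{Sub94} and Feder~\cite{Fed92} expressed stable matchings as fixed points of networks of gates, and Feder described the set of all fixed points by a 2-CNF formula. We use both ideas. Mayr and Subramanian~\cite{MS92} introduced the class $\mathsf{CC}$ of problems that reduce to evaluating a comparator circuit. Its complete problems include decision versions of stable marriage and of lexicographically first maximal matching. They also gave an $\Ot(\sqrt m)$ time algorithm for these circuits, which \autoref{thm:circuit} improves. The classes $\mathsf{CC}$ and $\mathsf{NC}$ are conjectured to be incomparable~\cite{MS92,CFL14}, so polylogarithmic time is not expected for the exact problems. It is achievable for the greedy matching when the edge order is \emph{random}~\cite{BFS12}, whereas we allow every order.

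\paragraph{Almost Stable Matchings}
Distributed algorithms for matchings with few blocking edges were given by Flor\'een, Kaski, Polishchuk, and Suomela~\cite{FKPS10} for bounded degrees, and by Ostrovsky and Rosenbaum~\cite{OR15} for arbitrary degrees. Recently, Chang and Chatterjee~\cite{CC26} achieved a constant number of rounds using shared randomness. The last two papers allow $\epsilon m$ blocking edges, so in a dense instance every agent may be in many of them. In \autoref{thm:approx} no blocking edge remains among the agents we keep. On the other hand, our model is stronger than theirs.

\paragraph{Interior Point Methods for Flows}
Trading iterations of an interior point method against augmenting paths is due to M\k{a}dry~\cite{Mad13,Mad16}. Kathuria, Liu, and Sidford~\cite{KLS20} reached $m^{1/3+o(1)}$ iterations for unit capacities. From them we borrow the idea of taking a long step by extending the barrier quadratically outside a box. Rounding flows by Eulerian partitions is due to Cohen~\cite{Coh95}, and \cite{FdV23} implements it by pairing edges and contracting the resulting cycles. None of these results applies to our problem as a black box, because pushing flow around an arbitrary cycle destroys stability.

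\paragraph{Other Tools}
The cycles in our Eulerian partitions play the role of the rotations of Irving and Leather~\cite{IL86}. We manipulate them by loop erasure and cycle popping, as in Wilson's algorithm~\cite{Wil96}. The test function arguments in Sections~\ref{sc:smooth} and~\ref{sc:rounding} are discrete analogues of Kru\v{z}kov's entropy inequalities for conservation laws~\cite{Kru70}.

\subsection{Technical Overview}
We view a stable matching as a $0/1$ flow in a network with $m$ gates. Each gate has two incoming and two outgoing arcs, and may use its second outgoing arc only if it uses the first. For a parameter $k$, we compute an integral flow with fewer than $k$ errors in time $\Ot(\min\{n/k,\sqrt{m/k}\})$, and then remove the errors in polylogarithmic time each. Balancing the two gives our bound.

\paragraph{Long Steps Through a Maximum Principle}
We replace each gate by a smooth version, and follow a path of solutions from a trivial system to the one we want. A change in the output of a smooth gate is a convex combination of the changes in its inputs. Hence the linearized systems are Laplacian, and the movement along the path obeys a maximum principle. This bound in the $\ell_\infty$ norm allows longer steps than the usual bound in the $\ell_2$ norm.

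\paragraph{Flow Rounding}
Rounding all values at a single threshold could create too many errors. Instead, we only fix the arcs whose value is far from the threshold. A test function argument shows that at most a quarter of the gates stay undecided, and we recurse on those. The errors of the $O(\log m)$ levels add up.

\paragraph{Eulerian Partitions and Augmenting Paths}
An error is removed by sending one unit along a walk that always takes the earliest unused arc. In a network with cycles this walk depends on its own past, so pointer jumping does not find it. We show that it can be found in polylogarithmic time from a \emph{schedule}: a partition of the arcs into trails, ordered such that each gate uses its first arc first. Moreover, the schedule can be updated afterwards. To compute a schedule, we use the rounding routine to split the network into two balanced parts, schedule both in parallel, and join the results by fewer than $k$ augmentations.

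\section{Preliminaries}\label{sc:prelim}
We first fix the model. Then we define the flow problem that we solve, and the parameter that corresponds to the number of agents.

\subsection{The Computational Model}\label{sc:model}
We work on a deterministic PRAM with polynomially many processors and words of logarithmic length. The following tasks take polylogarithmic time: sorting, prefix sums, following pointers and list ranking, and directed reachability (see~\cite{KR90}); solving a nonsingular rational linear system exactly~\cite{Csa76,Ber84}; and finding a satisfying assignment of a 2-CNF formula, or deciding that there is none~\cite{CL88}.

\subsection{Stable Flows}
A \emph{network} $N$ is a directed multigraph, with loops allowed, that has four kinds of vertices. A \emph{source} has one out-arc, no in-arc, and a label in $\{0,1\}$. A \emph{sink} has one in-arc and no out-arc. A \emph{relay} has one in-arc and one out-arc. A \emph{gate} has two in-arcs and two out-arcs, and the latter are called its \emph{first} and \emph{second} arc. There are equally many sources and sinks. The network is \emph{closed} if there are none. Arcs leaving a source are \emph{source arcs}, and arcs entering a sink are \emph{sink arcs}.

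We identify a set $Y$ of arcs with its indicator vector, and write $\overline Y$ for its complement. For an arc $e$, let $F(Y)_e$ be the value that its tail prescribes. For a source this is the label, and for a relay it is the value of $Y$ on the in-arc. For a gate it is the OR of the values on the two in-arcs if $e$ is the first arc, and their AND if $e$ is the second arc.

\begin{definition}
An arc $e$ is \emph{faulty} for $Y$ if $Y_e\neq F(Y)_e$. We call $Y$ a \emph{stable flow} if no arc is faulty.
\end{definition}

Equivalently, $Y$ agrees with the labels, satisfies flow conservation at relays and gates, and contains the second arc of a gate only if it contains the first. Since $F$ is monotone, iterating it from the empty set shows that a stable flow exists. We use three operations.
\begin{itemize}
\item \emph{Cutting} an arc replaces it by a tail half that ends in a new sink, and a head half that starts in a new source. We call this sink and source \emph{twins}. If we cut all faulty arcs, then $Y$ becomes a stable flow: the tail half of $e$ gets the value $F(Y)_e$, while the head half and the new source get $Y_e$.
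\item If $Y$ is a stable flow, then the arcs of $Y$ form a network $N[Y]$, and the other arcs form a network $N[\overline Y]$. A gate with exactly one in-arc in $Y$ is a relay in both.
\item The \emph{dual} of $N$ exchanges first and second arcs, and negates all labels. Its stable flows are the complements of the stable flows of $N$.
\end{itemize}

\subsection{Lanes}\label{sc:lanes}
A \emph{trail} is a directed walk without repeated arcs. A \emph{lane} is a trail that starts and ends at non-gates, and either leaves all its gates by the first arc (it is \emph{rising}) or leaves all its gates by the second arc (it is \emph{falling}). Our networks come with a partition of the arcs into lanes, so each gate lies on one rising and one falling lane. The \emph{width} is the number of lanes that contain a gate. With $m$ gates it is at most $2m$. Every network has such a partition once each arc is subdivided by a relay.

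Cutting an arc increases the width by at most one. A stable flow $Y$ is monotone along each lane, and changes value only at gates with exactly one in-arc in $Y$. Hence the widths of $N[Y]$ and $N[\overline Y]$ are at most that of $N$.

A network is \emph{reduced} if every lane contains a gate and no lane has a relay in its interior. To reduce a network, we set aside the components without gates, append the other gate-free lanes to neighboring lanes, and suppress the relays inside lanes. This takes polylogarithmic time and preserves the width.

\section{Smooth Flows and Laplacian Solving}\label{sc:smooth}
In this section we define a fractional version of stable flows and show how to compute it. We fix a reduced network with $m\geq1$ gates and $\ell\leq 2m$ lanes, each containing at most $D\leq m$ gates. Let $L\geq10\log_2(2m)$ be an integer, and let
\begin{equation}\label{eq:params}
B:=41L^3,\qquad \delta:=\frac1{600L^2B},\qquad 0<\gamma\leq\delta^4,\qquad \mu:=\frac\gamma D,
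\end{equation}
where $\gamma$ is a rational with $O(L)$ bits.

Let $\kappa\in[\gamma,1]$. A vector $x$ with one real entry per gate determines a value $u_e$ on every arc, as follows. At a gate $g$, let $a$ and $b$ be the values on the in-arcs of the rising and the falling lane, and let $c$ and $d$ be the values on the first and the second arc. We require
\begin{equation}\label{eq:gate}
c=a+x_g,\qquad d=b-x_g,\qquad\text{and we set}\qquad \sigma_g:=c-b=a-d.
\end{equation}
For a lane $t$, let $z_t$ and $o_t$ be the values on its initial and final arc. Let $\chi_t=1$ if $t$ is rising, and $\chi_t=-1$ otherwise. If $t$ starts at a source, let $p_t=1$ for label $1$ and $p_t=-1$ for label $0$. If $t$ starts at the relay where the lane $t'$ ends, let $p_t=o_{t'}$. We require
\begin{equation}\label{eq:start}
z_t=(1-\kappa)p_t+\kappa\chi_t .
\end{equation}
As $o_t=z_t+\chi_t\sum_{g\in t}x_g$, the vector $z$ is the fixed point of a contraction with factor $1-\kappa$. So $u$ and $\sigma$ are well-defined affine functions of $x$, and two vectors $x,x'$ give $\|u-u'\|_\infty\leq\|x-x'\|_1/\kappa$.

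\begin{definition}
We call $(x,u)$ a \emph{$\kappa$-smooth flow} if every gate has $x_g>0$ and $\sigma_g=\phi(x_g)$, where
\[ \phi(y):=\frac\mu y+\gamma\ln\Big(1+\frac1y\Big). \]
\end{definition}

An exact gate, with $c=\max\{a,b\}$ and $d=\min\{a,b\}$, corresponds to $x_g,\sigma_g\geq0$ and $x_g\sigma_g=0$. The first term of $\phi$ is the usual central path relaxation of this condition. The second term is what gives the bound in terms of $n$.

In a smooth flow we have
\begin{equation}\label{eq:spread}
c-\max\{a,b\}=\min\{a,b\}-d=\min\{x_g,\sigma_g\}>0,
\end{equation}
so $u$ is monotone along each lane. The function $y\ln(1+1/y)$ is increasing and at most $1$. Considering $y\leq 1/D$ and $y>1/D$ separately, it is also at most $(y+1/D)\ln(1+D)$. Therefore
\begin{equation}\label{eq:product}
\mu\ \leq\ x_g\sigma_g\ \leq\ \min\{2\gamma,\ \gamma L(x_g+1/D)\}.
\end{equation}
Since $b=d+x_g$, $a=d+\sigma_g$, and $c=d+x_g+\sigma_g$, every function $\psi$ with a locally Lipschitz derivative satisfies
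\begin{equation}\label{eq:local}
I_g(\psi):=\psi(c)+\psi(d)-\psi(a)-\psi(b)=\int_0^{x_g}\!\!\int_0^{\sigma_g}\psi''(d+\alpha+\alpha')\,d\alpha\,d\alpha'.
\end{equation}
Only the values of $\psi''$ on $[d,c]$ occur here. Summing over the gates, the terms telescope along the lanes:
\begin{equation}\label{eq:balance}
\sum_g I_g(\psi)=\sum_t\big(\psi(o_t)-\psi(z_t)\big).
\end{equation}
Our first use of this identity is to bound the values.

\begin{lemma}\label{lm:range}
Every $\kappa$-smooth flow satisfies $\|u\|_\infty\leq B$, and $\mu/(2B)\leq x_g,\sigma_g\leq2B$ for all $g$.
\end{lemma}
\begin{proof}
Let $\omega(y):=\max\{|y|-1,0\}$ and $\psi:=\omega^L$. This function is convex and vanishes at $\pm1$. Hence $\psi(z_t)\leq(1-\kappa)\psi(p_t)$ and $\sum_t\psi(p_t)\leq\sum_t\psi(o_t)$. So the right-hand side of \eqref{eq:balance} is at least $\gamma\sum_t\psi(o_t)$.

Let $W_t$ be the maximum of $\omega(u_e)$ on the lane $t$. It is attained at an end of the lane, so $\sum_tW_t^L\leq2\sum_t\psi(o_t)$. At a gate on the lanes $t$ and $t'$, we have $\psi''\leq L^2(W_t^{L-2}+W_{t'}^{L-2})$ on $[d,c]$. Also, $\sum_{g\in t}(x_g+1/D)\leq|o_t-z_t|+1\leq2W_t+3$. Now \eqref{eq:product}, \eqref{eq:local}, and \eqref{eq:balance} give
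\[ \sum_tW_t^L\leq \sum_t 2L^3(2W_t+3)W_t^{L-2}. \]
Put $H:=20L^3$. A term on the right is at most $W_t^L/2$ if $W_t\geq H$, and at most $H^L/2$ otherwise. Thus $\sum_tW_t^L\leq\ell H^L\leq(2H)^L$, and $\|u\|_\infty\leq2H+1\leq B$. By \eqref{eq:gate} we get $x_g,\sigma_g\leq2B$. The lower bounds follow from $x_g\sigma_g\geq\mu$.
\end{proof}

Next we prove the maximum principle. We write $h:=\max\{\gamma,\sqrt\mu\}$.

\begin{lemma}\label{lm:step}
Let $(x,u)$ be $\kappa$-smooth and let $(x',u')$ be $\kappa'$-smooth, where $\kappa'\leq\kappa\leq(1+\eta)\kappa'$. Then $|\ln x_g-\ln x'_g|\leq4\eta B/h$ for all $g$. In particular, there is at most one $\kappa$-smooth flow.
\end{lemma}
\begin{proof}
At each gate we have $b-a=x_g-\phi(x_g)$. The derivative of $y-\phi(y)$ exceeds $1$, so $x_g-x_g'=\alpha((b-b')-(a-a'))$ for some $\alpha\in(0,1)$. This gives
\[ c-c'=(1-\alpha)(a-a')+\alpha(b-b'),\qquad d-d'=\alpha(a-a')+(1-\alpha)(b-b'). \]
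Let $\Delta:=\|u-u'\|_\infty$. If $\Delta$ is attained on an out-arc of a gate, then it is attained on both in-arcs. Walking backwards along a lane, we find that it is attained on the initial arc of a lane $t$. By \eqref{eq:start},
\[ \Delta=|(1-\kappa')(p_t-p_t')+(\kappa-\kappa')(\chi_t-p_t)|\leq(1-\kappa')\Delta+2\eta\kappa'B. \]
Hence $\Delta\leq2\eta B$, and $b-a$ changes by at most $4\eta B$ at each gate. Finally, the derivative of $y-\phi(y)$ with respect to $\ln y$ is $y+\mu/y+\gamma/(1+y)\geq h$.
\end{proof}

For fixed $\kappa$, write $\sigma=Jx+q$. We claim that
\begin{equation}\label{eq:monotone}
w^TJw\geq0\qquad\text{for all real vectors }w.
\end{equation}
Indeed, \eqref{eq:gate} implies $c^2+d^2-a^2-b^2=2x_g\sigma_g$, and the same identity holds for the differences of two solutions of \eqref{eq:gate}. Let $\hat o_t$ and $\hat z_t$ be the differences caused by adding $w$ to $x$. Then $2w^TJw=\sum_t(\hat o_t^2-\hat z_t^2)$, which is nonnegative by \eqref{eq:start}.

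By a \emph{Laplacian system} we mean a nonsingular system with matrix $I-P$, where $P$ is nonnegative with all row and column sums at most $1$. Such a matrix is the Laplacian of a weighted Eulerian digraph, with the row and column of one vertex removed.

\begin{lemma}\label{lm:correct}
Let $(x^*,u^*)$ be $\kappa$-smooth, and suppose we know $\bar x$ with $0.9\bar x\leq x^*\leq1.1\bar x$. Assume that $\kappa$ and the entries of $\bar x$ have $O(L)$ bits. For any constant $C$, we can compute $x^*$ and $u^*$ up to error $2^{-CL}$ by solving $O(L)$ Laplacian systems whose entries have $O(L)$ bits.
\end{lemma}
\begin{proof}
Let $R$ be the diagonal matrix with entries $r_g:=-\phi'(\bar x_g)>0$. We start with $x=\bar x$. In each iteration, we let $y$ be the coordinatewise projection of $x$ onto the box $[0.9\bar x,1.1\bar x]$, and replace $x$ by the solution $x^+$ of
\begin{equation}\label{eq:newton}
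(J+R)x^++q=\rho,\qquad\text{where }\rho_g:=\phi(y_g)+r_gy_g.
\end{equation}
The matrix $J+R$ is nonsingular by \eqref{eq:monotone}.

We have $-\phi'(y)=\mu/y^2+\gamma/(y+y^2)$. On the box this lies between $r_g/1.21$ and $r_g/0.81$, so the function $y\mapsto\phi(y)+r_gy$ is $(r_g/4)$-Lipschitz there. Equation \eqref{eq:newton} holds for $x^+=y=x^*$, and $|y_g-x_g^*|\leq|x_g-x_g^*|$. Write $\|w\|_R^2:=w^TRw$. Then \eqref{eq:monotone} and the Cauchy--Schwarz inequality give
\[ \|x^+-x^*\|_R^2\leq(x^+-x^*)^T(J+R)(x^+-x^*)\leq\tfrac14\|x^+-x^*\|_R\,\|x-x^*\|_R. \]
By \autoref{lm:range}, all $r_g$ lie between $2^{-O(L)}$ and $2^{O(L)}$. So $O(L)$ iterations suffice for $x^*$, and thereby for $u^*$. By the same inequality, an error of $\zeta$ per entry in $\rho$ or $x^+$ adds at most $2^{O(L)}\zeta$ to the distance. Hence we may round both vectors to $O(L)$ bits in each iteration.

In terms of the arc values, \eqref{eq:newton} says $(c-b)+r_g(c-a)=\rho_g$ at each gate. Together with $c+d=a+b$ this is
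\[ c=\frac{r_ga+b+\rho_g}{1+r_g},\qquad d=\frac{a+r_gb-\rho_g}{1+r_g}. \]
These equations and \eqref{eq:start} form a Laplacian system for $u$, from which we read off $x^+_g=c-a$.
\end{proof}

\begin{theorem}\label{thm:smooth}
The $\gamma$-smooth flow $(x,u)$ exists. We can compute $\tilde u$ with $\|\tilde u-u\|_\infty\leq\mu/(4B)$ in time $\poly(L)\cdot\min\{1/\gamma,\sqrt{D/\gamma}\}$.
\end{theorem}
\begin{proof}
First let $\kappa=1$. Then $\sigma_g$ equals $2+x_g$ plus the entries of $x$ at the earlier gates on the two lanes through $g$. The function $\phi$ is a decreasing bijection of $(0,\infty)$. So $x\mapsto(\phi^{-1}(\sigma_g))_g$ maps the box $[0,\phi^{-1}(2)]^m$ continuously to itself, and Brouwer's theorem gives a $1$-smooth flow.

The parameters \eqref{eq:params} ensure $\gamma\ln(1+3/\mu)\leq\gamma L+\gamma\ln(3/\gamma)\leq0.1$. Hence $\phi(\mu)<2$, which gives $x_g<\mu$. It follows that $2\leq\sigma_g\leq2+2D\mu\leq2.1$, and so $x_g\geq\mu/3$. Thus $\mu/x_g=\sigma_g-\gamma\ln(1+1/x_g)$ lies in $[1.9,2.1]$, and $\bar x_g:=\mu/2$ is a valid input for \autoref{lm:correct}.

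Consider the set of $\kappa\in[\gamma,1]$ for which a smooth flow exists. It is closed by \autoref{lm:range}. It is relatively open by the implicit function theorem, since the Jacobian $J-\operatorname{diag}(\phi'(x_g))$ is nonsingular by \eqref{eq:monotone}. So it is the whole interval.

Let $\eta:=h/(200B)$. We lower $\kappa$ from $1$ to $\gamma$ through $O(L/\eta)$ rationals with $O(L)$ bits, such that consecutive ratios are at most $1+\eta$. By \autoref{lm:step}, each $x_g$ changes by a factor of at most $e^{1/50}$ per step. So a sufficiently accurate solution of one step is a valid input to \autoref{lm:correct} for the next step. The total time is $\poly(L)/h$.
\end{proof}

\section{Flow Rounding}\label{sc:rounding}
We now turn smooth flows into sets of arcs with few faults. The last part of the following theorem will serve for divide and conquer in \autoref{sc:schedules}.

\begin{restatable}{theorem}{ThmRound}\label{thm:round}
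Given a network with $m$ gates and width $n$, and an integer $k\geq1$, we can compute a set $Y$ with fewer than $k$ faulty arcs in time $\Ot(1+\min\{n/k,\sqrt{m/k}\})$. If the network is closed, we can also ensure that at most $3m/4$ gates have both in-arcs in $Y$, and at most $3m/4$ gates have both in-arcs in $\overline Y$.
\end{restatable}

We need two lemmas. In both, we use the setting of \autoref{sc:smooth}, and $(x,u)$ is the $\gamma$-smooth flow. Put $\Lambda:=3\gamma LB\ell$. From \eqref{eq:start}, \eqref{eq:product}, and \autoref{lm:range} we get
\begin{equation}\label{eq:budget}
\sum_gx_g\sigma_g\leq\gamma L\ell(2B+1)\leq\Lambda,\qquad \sum_t|z_t-p_t|\leq\gamma\ell(B+1)\leq\Lambda.
\end{equation}
The first lemma says that few gates are close to a threshold.

\begin{lemma}\label{lm:window}
Let $\theta\in\R$, and suppose that $\theta=0$ or that the network is closed. Then at most $36\delta LB\ell D$ gates have both $|a-\theta|\leq3\delta$ and $|b-\theta|\leq3\delta$.
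\end{lemma}
\begin{proof}
Let $\beta:=4\delta$. Define $\psi(y):=(y-\theta)^2/2$ for $|y-\theta|\leq\beta$, and $\psi(y):=\beta|y-\theta|-\beta^2/2$ otherwise. This function is convex and $\beta$-Lipschitz, so $I_g(\psi)\geq0$ for every gate. By \eqref{eq:product} we have $\min\{x_g,\sigma_g\}\leq\sqrt{2\gamma}\leq\delta$. For a gate as in the statement, \eqref{eq:spread} thus shows that $\psi''=1$ on $(d,c)$, and so $I_g(\psi)=x_g\sigma_g\geq\mu$. If there are $K$ such gates, then \eqref{eq:balance} and \eqref{eq:budget} give
\[ \mu K\leq\beta\Lambda+\sum_t\big(\psi(o_t)-\psi(p_t)\big). \]
In the last sum the contributions of the relays cancel, so it is zero for a closed network.

Now let $\theta=0$. Each source contributes $-\psi(1)$, and there are as many sinks as sources. Moreover, $\psi(y)-\psi(1)\leq\frac\beta2(y^2-1)$ for all $y$. So the sum is at most
\[ \frac\beta2\sum_t(o_t^2-p_t^2)=\frac\beta2\Big(2\sum_gx_g\sigma_g+\sum_t(z_t^2-p_t^2)\Big)\leq\frac\beta2(2\Lambda+\gamma\ell). \]
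Here we used \eqref{eq:balance} for the function $y^2$, and $z_t^2\leq(1-\gamma)p_t^2+\gamma$. In both cases we obtain $K\leq3\beta\Lambda/\mu=36\delta LB\ell D$.
\end{proof}

The second lemma compares the smooth flow to an arbitrary set of arcs. Let $\xi_\theta$ be the continuously differentiable function that is $0$ up to $\theta-\delta$, is $1$ from $\theta+\delta$ on, and has second derivative $\delta^{-2}$ on $(\theta-\delta,\theta)$ and $-\delta^{-2}$ on $(\theta,\theta+\delta)$. It is nondecreasing and $(1/\delta)$-Lipschitz.

\begin{lemma}\label{lm:compare}
Suppose that $|\theta|\leq1/2$ or that the network is closed, and let $X_e:=\xi_\theta(u_e)$. Then every set $Y$ of arcs satisfies
\[ \sum_e|X_e-F(Y)_e|\ \leq\sum_{e\text{ not a sink arc}}|X_e-Y_e|\ +\ 2\Lambda/\delta^2. \]
\end{lemma}
\begin{proof}
At each vertex other than a sink, we compare the sum of $|X_e-F(Y)_e|$ over the out-arcs to the sum of $|X_e-Y_e|$ over the in-arcs.

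Consider a gate. If both or none of its in-arcs are in $Y$, then the two sums differ by $|I_g(\xi_\theta)|\leq x_g\sigma_g/\delta^2$. If exactly one in-arc is in $Y$, then the first sum is $1-\xi_\theta(c)+\xi_\theta(d)$. This is at most the second sum, because $c\geq a,b\geq d$.

At the start of a lane $t$, the first sum exceeds the second by at most $|\xi_\theta(z_t)-\xi_\theta(p_t)|\leq|z_t-p_t|/\delta$. For a source, this uses that $\xi_\theta(p_t)$ equals the label. We add up these inequalities and apply \eqref{eq:budget}.
\end{proof}

\ThmRound*
\begin{proof}
We may assume $m\geq1$ and $k\leq n$. We fix $L:=\lceil10\log_2(2m)\rceil$, the values $B$ and $\delta$ from \eqref{eq:params}, and $\gamma:=\delta^4k/n$. These numbers, as well as $n$, stay the same throughout the following recursion. A call on a network $N$ with $m'$ gates consists of these steps.
\begin{enumerate}
\item\label{step:prepare} Give the components without gates a stable flow, and stop if $m'=0$. Reduce the rest. With $D:=\lceil m'/n\rceil$, insert relays between gates to break the lanes into lanes with at most $D$ gates.
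\item Compute $\tilde u$ by \autoref{thm:smooth}. In the topmost call on a closed network, let $\theta$ be a median of the numbers $(\tilde a+\tilde b)/2$ over all gates. In every other call let $\theta:=0$.
\item Call an arc \emph{high} if $\tilde u_e\geq\theta+2\delta$, \emph{low} if $\tilde u_e\leq\theta-2\delta$, and \emph{undecided} otherwise. Set $Y_e:=1$ on high arcs and $Y_e:=0$ on low arcs.
\item\label{step:sub} Build a network $N'$ as follows. Redirect each decided arc $e$ to a new sink, and feed its former head from a new source with label $Y_e$. Then replace each gate that is fed by a new source by two relays. If that source has label $1$, it is connected to the first arc and the other in-arc to the second. If it has label $0$, it is connected to the second arc and the other in-arc to the first.
\item Recursively compute $Y'$ for $N'$, and set $Y_e:=Y'_e$ on the undecided arcs.
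\item Undo step~\ref{step:prepare}. Arcs that were merged into one arc all get its value. A subdivided arc gets the value of its second half.
\end{enumerate}
The last step does not increase the number of faults, and it preserves the values on source arcs, on sink arcs, and on the in-arcs of gates. So in the analysis we let $N$ be the network after step~\ref{step:prepare}.

\emph{Width.} By \eqref{eq:spread}, \autoref{lm:range}, and the accuracy of $\tilde u$, every gate has $\tilde c\geq\tilde a,\tilde b\geq\tilde d$. So the undecided arcs of a lane are consecutive. The gates of $N'$ are those with two undecided in-arcs, and we call them \emph{surviving}. Consider a non-surviving gate that lies between two surviving gates on a rising lane. Its other in-arc is decided. That arc is not high, as otherwise the first arc would be high. So it is low, and step~\ref{step:sub} keeps the lane connected at this gate. Falling lanes are symmetric. Hence the surviving gates of each lane of $N$ lie on one lane of $N'$, and the width of $N'$ is at most that of $N$.

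\emph{Number of gates.} Step~\ref{step:prepare} adds at most $2m'/D\leq2n$ lanes. So in the first $L$ levels of the recursion we have $\ell\leq3Ln$, and therefore $\ell D\leq\ell+\ell m'/n\leq4Lm'$. Undecided arcs satisfy $|u_e-\theta|\leq3\delta$. By \autoref{lm:window}, at most $144\delta L^2Bm'\leq m'/4$ gates survive. Thus there are fewer than $L$ levels in total. Since $D\leq3m/n$, the running time follows from \autoref{thm:smooth}. In each call, the error term of \autoref{lm:compare} is at most
\[ S:=18\gamma L^2Bn/\delta^2=18\delta^2L^2Bk. \]

\emph{Faults.} The output $Y$ of a call with $\theta=0$ has two properties.
\begin{itemize}
\item[(a)] No source arc is faulty.
\item[(b)] For every stable flow $Z$, the sets $Y$ and $Z$ differ on at most $2S$ sink arcs.
\end{itemize}
Components without gates contribute to neither. Property (a) holds because the value on a source arc is within $2\gamma$ of $p_t=\pm1$. For (b), apply \autoref{lm:compare} to $Z=F(Z)$ with threshold $1/2$. It shows that the sum of $|\xi_{1/2}(u_e)-Z_e|$ over the sink arcs is at most $S$. So at most $S$ sink arcs in $Z$ fail to be high. With threshold $-1/2$, at most $S$ sink arcs outside $Z$ fail to be low.

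Now consider any call with $m'\geq 1$, and let $F'$ be the map $F$ of the network $N'$. Let $Z'$ be a stable flow of $N'$. Let $Z$ agree with $Z'$ on the undecided arcs and with $Y$ on the decided arcs. By the construction of $N'$ and by (a) for $Y'$, every arc $e$ of $N$ satisfies
\[ F(Z)_e=F'(Z')_e=Z'_e\qquad\text{and}\qquad F(Y)_e=F'(Y')_e. \]
We apply \autoref{lm:compare} to $Z$ with the threshold $\theta$ of the call. On undecided arcs we have $F(Z)_e=Z_e$, so their terms on the right also appear on the left. On decided arcs we have $X_e=Z_e=Y_e$. It follows that $Y$ and $Z'$ differ on at most $S$ decided arcs. These arcs are sink arcs of $N'$. So by (b) for $Y'$, the sets $Y$ and $Y'$ differ on at most $3S$ arcs of $N$. Any other arc is faulty for $Y$ in $N$ exactly if it is faulty for $Y'$ in $N'$. Thus each level adds at most $3S$ faults, and the total is at most $3LS=54\delta^2L^3Bk<k$.

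\emph{Balance.} In the topmost call on a closed network, take a gate with both in-arcs in $Y$. Neither of them is low. If $(\tilde a+\tilde b)/2\leq\theta$, then neither is high, so the gate survives. By the choice of $\theta$, there are thus at most $m/2+m/4$ gates with both in-arcs in $Y$. The argument for $\overline Y$ is symmetric.
\end{proof}

\section{Ordered Eulerian Partitions}\label{sc:schedules}
In this section we develop the structure from which we obtain augmenting paths. Its definition does not depend on the labels of the sources.

\begin{definition}
A \emph{schedule} is a sequence of trails that partition the arcs, each closed or running from a source to a sink, such that in their concatenation the first arc of each gate precedes its second arc. It is \emph{simple} if all trails are simple cycles or simple paths.
\end{definition}

If we remove the initial trail of a schedule from the network, and discard isolated vertices, then the other trails are a schedule of the remaining network.

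\begin{lemma}\label{lm:simple}
A schedule can be turned into a simple schedule in polylogarithmic time.
\end{lemma}
\begin{proof}
We traverse each trail while maintaining a simple path, and erase a cycle whenever the next arc closes one. We replace the trail by its cycles in order of erasure, followed by the final path. For a closed trail that path is empty. Suppose that both out-arcs of a gate are on the trail. The first arc is erased no later than the moment the trail returns to the gate, and the second arc is traversed after that moment. So we obtain a schedule.

The path after $j$ steps is found by starting at the initial vertex and following, at each vertex, the out-arc used most recently within these $j$ steps, until we reach the current vertex. We compute this path for all $j$ in parallel. This gives the time at which each arc is erased, and hence the cycles.
\end{proof}

The next lemma is our augmentation step. As in~\cite{FdV23}, we obtain a tour by pairing the arcs at each vertex and following the pairs. The difference is that here the pairing must respect the order of the out-arcs.

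\begin{lemma}\label{lm:front}
Given a schedule and a source $s$, we can compute in polylogarithmic time a schedule whose initial trail starts at $s$.
\end{lemma}
\begin{proof}
We make the schedule simple, and add to each path a \emph{return arc} from its sink to its source. Now the arcs are partitioned into simple cycles $C_1,\dots,C_r$, and the first arc of each gate lies on an earlier cycle than the second. The \emph{greedy tour} $T$ starts at $s$, always takes the earliest unused out-arc, and ends when it returns to $s$. It cannot get stuck, since in-degrees equal out-degrees.

Call a cycle \emph{exposed} if it leaves each of its vertices by the earliest out-arc present. We use the following observation.
\begin{quote}
$(\ast)$ Deleting an exposed cycle $C$ that avoids $s$ changes the greedy tour only by removing one traversal of $C$, if the tour meets $C$ at all.
\end{quote}
Indeed, when the tour first reaches a vertex of $C$, it runs once around $C$. From then on it behaves as if $C$ had been deleted.

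The cycle $C_1$ is exposed. If it contains $s$, then $T=C_1$. Otherwise $(\ast)$ applies. By induction on $r$, the arcs of $T$ are therefore a union of cycles $C_i$. We list $T$, followed by the other cycles in their old order, and delete the return arcs. This breaks $T$ into trails from sources to sinks, and the initial one starts at $s$. If $T$ contains the second arc of a gate, then it contains the first arc earlier. So the result is a schedule.

It remains to compute $T$. For each gate $g$ in parallel, we determine the arc by which $T$ first enters $g$, if there is one. Write $C_i\to C_j$ if $i<j$ and the two cycles share a vertex. Call a cycle \emph{blocked} if it meets $\{s,g\}$, or is reachable under $\to$ from a cycle that does. We delete the unblocked cycles. All predecessors of an unblocked cycle are unblocked. So if we think of the deletions as happening in order, each cycle is exposed when it is deleted. By $(\ast)$, the arc by which the tour first enters $\{s,g\}$ does not change.

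In the remaining graph, let each vertex point along its earliest out-arc. Along these pointers, the index of the cycle containing the current arc never increases. So a cycle of pointers is an exposed cycle $C_i$. It has no blocked predecessor, and since it is blocked itself, it meets $\{s,g\}$. Hence the tour follows the pointers without repeating a vertex until it enters $\{s,g\}$. We find this entry by pointer jumping. If it is at $s$, then $T$ does not visit $g$.

At each visited gate, we now pair the arc of first entry with the first arc, and the other in-arc with the second arc. Following these pairs from $s$ gives $T$.
\end{proof}

From now on we write $\tau:=\min\{\sqrt n,m^{1/3}\}$. For $k=\lceil\tau\rceil$ we have $\min\{n/k,\sqrt{m/k}\}\leq\tau$.

\begin{theorem}\label{thm:schedule}
A simple schedule of a network with $m\geq1$ gates and width $n$ can be computed in $\Ot(\tau)$ time.
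\end{theorem}
\begin{proof}
We use a recursion in which $k:=\lceil\tau\rceil$ stays fixed. If there are no gates, we return the components in any order. Otherwise we proceed as follows.
\begin{enumerate}
\item\label{step:close} Pair the sinks with the sources arbitrarily, and merge each pair into a relay. This gives a closed network $N^\circ$.
\item Compute a balanced set $Y$ for $N^\circ$ by \autoref{thm:round}. Cut its faulty arcs, so that $Y$ is a stable flow of the resulting network $N^c$.
\item Recursively schedule $N^c[Y]$ and $N^c[\overline Y]$ in parallel, and concatenate the results in this order.
\item\label{step:glue} While a source remains, pick one, say $s_0$, and set $s:=s_0$. Apply \autoref{lm:front} to $s$, and move the initial trail from the network to the end of an output list. Let $s$ be the twin of the sink at which this trail ends, and repeat until $s=s_0$. When no source remains, append the rest of the schedule to the list.
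\item\label{step:open} Rejoin the halves of the cut arcs, and apply \autoref{lm:simple}. Then undo step~\ref{step:close}, which breaks some cycles into paths from sources to sinks.
\end{enumerate}

If a gate has exactly one out-arc in $Y$, then this is its first arc. So the concatenation is a schedule of $N^c$.

In step~\ref{step:glue}, every removed source other than the current $s_0$ has had its twin sink removed as well. So the twin of a newly reached sink is either $s_0$ or still present, and the step is well defined. The output list is a schedule of $N^c$. The trails listed for one choice of $s_0$ are consecutive. They form a closed trail of $N^\circ$ when each cut arc takes the position of its tail half. The trails appended at the end are closed as well. Hence step~\ref{step:open} first obtains a schedule of $N^\circ$, and then a simple schedule of the input.

The number of gates drops by a factor $3/4$ per level, so there are $O(\log m)$ levels and polynomially many calls. The width and the number of arcs grow by less than $k$ per level, so all widths are $\Ot(n)$. Thus \autoref{thm:round} takes $\Ot(\tau)$ time in each call. Step~\ref{step:glue} uses \autoref{lm:front} once per source of $N^c$, that is, fewer than $k$ times.
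\end{proof}

\section{Exact Stable Flow}\label{sc:exact}
We combine rounding with augmentation to find an exact solution. Pseudocode is given in \autoref{app:algorithm}.

\begin{theorem}\label{thm:flow}
A stable flow of a network with $m\geq1$ gates and width $n$ can be computed in $\Ot(\tau)$ time.
\end{theorem}
\begin{proof}
We apply \autoref{thm:round} with $k:=\lceil\tau\rceil$ and cut the faulty arcs. This gives a stable flow $Y$ of a network $N^c$ with fewer than $k$ pairs of twins. We will change the labels of the twin sources, keeping $Y$ stable, until both halves of every cut arc have the same value. Rejoining the halves then gives a stable flow of the input. Say that a cut arc has a \emph{surplus} if only its tail half is in $Y$, and a \emph{deficit} if only its head half is in $Y$.

In the first phase, we compute a schedule of $N^c[\overline Y]$ by \autoref{thm:schedule}. As long as some cut arc has a surplus, we apply \autoref{lm:front} to its twin source. We give this source the label $1$, and move the initial trail from the schedule into $Y$. Flow conservation is preserved. If the trail contains the second arc of a gate, then the first arc is on the trail or already in $Y$. So $Y$ remains stable, and the remaining trails are a schedule of the new $N^c[\overline Y]$. Each twin source is used at most once, so after fewer than $k$ augmentations there is no surplus.

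In the second phase, we do the same for $\overline Y$ in the dual network. This removes trails from $Y$ until there is no deficit. A head half leaves $Y$ only when its tail half is already outside $Y$, and no arc enters $Y$. So no surplus is created.

In total we use one call to \autoref{thm:round}, two calls to \autoref{thm:schedule} with width at most $n+k$, and fewer than $2k$ calls to \autoref{lm:front}.
\end{proof}

Two more schedules describe all solutions.

\begin{theorem}\label{thm:all}
In $\Ot(\tau)$ time we can compute a system of implications $Z_e\Rightarrow Z_{e'}$ and constraints $Z_e=0$ or $Z_e=1$, whose solutions are exactly the stable flows.
\end{theorem}
\begin{proof}
We compute a stable flow $Y$, a simple schedule of $N[\overline Y]$, and a simple schedule of the dual of $N[Y]$. Together their trails partition the arcs. The system requires that $Z$ is constant on each trail, that it agrees with the labels, and that the second arc of each gate implies the first. Every solution satisfies flow conservation, so it is a stable flow.

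Conversely, let $Z$ be a stable flow. We must show that it is constant on each trail. At each relay or gate, the out-arcs in $Y$ and the out-arcs in $Z$ are nested sets. Hence $Y\cup Z$ has at least as many in-arcs as out-arcs there. The sum of these differences is the number of source arcs minus the number of sink arcs in $Y\cup Z$. This is at most $0$, since $Y\cup Z$ has the same source arcs as $Y$, and $Y$ has equally many of both. So $Y\cup Z$ satisfies flow conservation and has the same sink arcs as $Y$. Thus $Z\setminus Y$ is a stable flow of $N[\overline Y]$ without source or sink arcs.

Let $C$ be the initial trail in the schedule of $N[\overline Y]$. It leaves each vertex by the earliest out-arc of that network. So if $Z\setminus Y$ contains an arc of $C$, then it contains the next arc too. If $C$ is a cycle, it is therefore contained in $Z\setminus Y$ or disjoint from it. If $C$ is a path, it is disjoint from $Z\setminus Y$, because it ends in a sink arc. After removing $C$, the rest of $Z\setminus Y$ is a stable flow of the remaining network. By induction, $Z$ is constant on all trails of $N[\overline Y]$. The same argument in the dual network handles the trails of $N[Y]$.
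\end{proof}

\section{Stable Matching}\label{sc:matching}
Finally, we derive the results from the introduction. We use the standard translation into a network~\cite{Sub94,Fed92}.

Given a stable marriage instance, we create one gate per acceptable pair. Each agent gets a lane that runs from its own source to its own sink, and visits its pairs from most to least preferred. The lane of a man is falling, and its source has label $1$. The lane of a woman is rising, and its source has label $0$. This network has $m$ gates and width at most $n$. For a set $Y$ of arcs, we call a pair \emph{tight} if the man's in-arc at its gate is in $Y$ and the woman's in-arc is not.

\begin{lemma}\label{lm:translate}
Mapping $Y$ to its tight pairs is a bijection from stable flows to stable matchings. Along the lane of an agent, $Y$ changes its value exactly at the pair in which the agent is matched.
\end{lemma}
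\begin{proof}
Let $Y$ be a stable flow. At a tight gate, the man's value changes from $1$ to $0$ and the woman's from $0$ to $1$. At any other gate neither value changes. So the tight pairs form a matching, and this matching determines $Y$. At a pair that is not tight, the value of one of the two agents has already changed. That agent has a better partner, so the pair does not block.

Conversely, given a stable matching, let the value on each lane change exactly at the matched pair. Then the matched pairs are tight. No other pair is tight, since it would block. So no arc is faulty.
\end{proof}

\ThmMarriage*
\begin{proof}
We compute the system of \autoref{thm:all}. It is satisfiable, so its least solution consists of the variables that are reachable by implications from those set to $1$. In this stable flow, the value on each man's lane drops as early as in any stable flow. By \autoref{lm:translate}, its tight pairs are the man-optimal matching.
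\end{proof}

\ThmRoommates*
\begin{proof}
We replace each agent $v$ by a man $v^+$ and a woman $v^-$, and each edge $\{v,w\}$ by the pairs $(v^+,w^-)$ and $(w^+,v^-)$. Both copies inherit the preferences of $v$. A matching of the original graph is stable exactly if its doubled version is stable. A matching of the new instance is such a doubled version exactly if, for each $v$, the agents $v^+$ and $v^-$ are both unmatched or have partners of the same rank.

By \autoref{lm:translate}, this condition says that for all $v$ and $i$, the $i$th arcs on the lanes of $v^+$ and $v^-$ have opposite values. We add these constraints to the system of \autoref{thm:all}, and solve the resulting 2-CNF formula.

For the second claim, let every vertex rank its edges by the given order. The greedy matching is stable. By induction along the order, every stable matching contains an edge exactly if it contains no earlier adjacent edge. So the greedy matching is the only stable matching.
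\end{proof}

\ThmCircuit*
\begin{proof}
The circuit is an acyclic network whose sources are labeled by the inputs. Its unique stable flow gives the values on all wires. After subdividing each arc we have width $2m$, and we apply \autoref{thm:flow}.
\end{proof}

\ThmApprox*
\begin{proof}
We apply \autoref{thm:round} with $k:=\lceil\epsilon n/3\rceil$, and obtain a set $Y$ with $f<\epsilon n/3$ faulty arcs. Call an agent \emph{bad} if its lane contains a faulty arc. Between any two tight pairs on a lane there is a faulty arc. So the bad agents are in at most $2f$ tight pairs, and every other agent is in at most one. We delete the bad agents and all agents that form a tight pair with one of them. These are at most $3f$ agents.

If a remaining agent is in a tight pair, then the other agent of that pair remains too. So the tight pairs of the remaining agents form a matching among them. Their lanes have no faults, so this matching is stable by the argument of \autoref{lm:translate}.
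\end{proof}

\begin{thebibliography}{CMSV17}
\addcontentsline{toc}{section}{References}
\small
\bibitem[Ber84]{Ber84} S. J. Berkowitz. On computing the determinant in small parallel time using a small number of processors. \emph{Inf. Process. Lett.} 18, 1984.
\bibitem[BFS12]{BFS12} G. E. Blelloch, J. T. Fineman, and J. Shun. Greedy sequential maximal independent set and matching are parallel on average. \emph{SPAA}, 2012.
\bibitem[CC26]{CC26} Y.-J. Chang and K. Chatterjee. A few shared random bits suffice for constant-round almost stable matching. arXiv:2608.24102, 2026.
\bibitem[CFL14]{CFL14} S. A. Cook, Y. Filmus, and D. T. M. L\^e. The complexity of the comparator circuit value problem. \emph{ACM Trans. Comput. Theory} 6, 2014.
\bibitem[CL88]{CL88} S. A. Cook and M. Luby. A simple parallel algorithm for finding a satisfying truth assignment to a 2-CNF formula. \emph{Inf. Process. Lett.} 27, 1988.
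\bibitem[CMSV17]{CMSV17} M. B. Cohen, A. M\k{a}dry, P. Sankowski, and A. Vladu. Negative-weight shortest paths and unit capacity minimum cost flow in $\Ot(m^{10/7}\log W)$ time. \emph{SODA}, 2017.
\bibitem[Coh95]{Coh95} E. Cohen. Approximate max-flow on small depth networks. \emph{SIAM J. Comput.} 24, 1995.
\bibitem[Csa76]{Csa76} L. Csanky. Fast parallel matrix inversion algorithms. \emph{SIAM J. Comput.} 5, 1976.
\bibitem[FdV23]{FdV23} S. Forster and T. de Vos. The Laplacian paradigm in deterministic congested clique. arXiv preprint, April 2023.
\bibitem[Fed92]{Fed92} T. Feder. A new fixed point approach for stable networks and stable marriages. \emph{J. Comput. Syst. Sci.} 45, 1992.
\bibitem[FKPS10]{FKPS10} P. Flor\'een, P. Kaski, V. Polishchuk, and J. Suomela. Almost stable matchings by truncating the Gale--Shapley algorithm. \emph{Algorithmica} 58, 2010.
\bibitem[FMP00]{FMP00} T. Feder, N. Megiddo, and S. A. Plotkin. A sublinear parallel algorithm for stable matching. \emph{Theor. Comput. Sci.} 233, 2000. Announced at SODA 1994.
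\bibitem[GS62]{GS62} D. Gale and L. S. Shapley. College admissions and the stability of marriage. \emph{Amer. Math. Monthly} 69, 1962.
\bibitem[IL86]{IL86} R. W. Irving and P. Leather. The complexity of counting stable marriages. \emph{SIAM J. Comput.} 15, 1986.
\bibitem[Irv85]{Irv85} R. W. Irving. An efficient algorithm for the ``stable roommates'' problem. \emph{J. Algorithms} 6, 1985.
\bibitem[KLS20]{KLS20} T. Kathuria, Y. P. Liu, and A. Sidford. Unit capacity maxflow in almost $O(m^{4/3})$ time. \emph{FOCS}, 2020.
\bibitem[KR90]{KR90} R. M. Karp and V. Ramachandran. Parallel algorithms for shared-memory machines. \emph{Handbook of Theoretical Computer Science, Volume A}, 1990.
\bibitem[Kru70]{Kru70} S. N. Kru\v{z}kov. First order quasilinear equations in several independent variables. \emph{Math. USSR Sbornik} 10, 1970.
\bibitem[Mad13]{Mad13} A. M\k{a}dry. Navigating central path with electrical flows: From flows to matchings, and back. \emph{FOCS}, 2013.
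\bibitem[Mad16]{Mad16} A. M\k{a}dry. Computing maximum flow with augmenting electrical flows. \emph{FOCS}, 2016.
\bibitem[MS92]{MS92} E. W. Mayr and A. Subramanian. The complexity of circuit value and network stability. \emph{J. Comput. Syst. Sci.} 44, 1992.
\bibitem[OR15]{OR15} R. Ostrovsky and W. Rosenbaum. Fast distributed almost stable matchings. \emph{PODC}, 2015. arXiv:1408.2782.
\bibitem[Sub94]{Sub94} A. Subramanian. A new approach to stable matching problems. \emph{SIAM J. Comput.} 23, 1994.
\bibitem[Wil96]{Wil96} D. B. Wilson. Generating random spanning trees more quickly than the cover time. \emph{STOC}, 1996.
\end{thebibliography}

\appendix
\section{Stable Flow Algorithm}\label{app:algorithm}
For reference, we list the algorithm of \autoref{thm:flow}. Here \textsc{Round}, \textsc{Schedule}, and \textsc{Front} denote the routines of \autoref{thm:round}, \autoref{thm:schedule}, and \autoref{lm:front}.

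\medskip
\begin{algorithm}[H]
\caption{\textsc{StableFlow}$(N)$}
\KwIn{a network $N$ with $m$ gates and width $n$}
$k\leftarrow\lceil\min\{\sqrt n,m^{1/3}\}\rceil$\;
$Y\leftarrow\textsc{Round}(N,k)$\;
cut the faulty arcs, so that $Y$ is a stable flow of the resulting network $N^c$\;
\For{$i=1$ \KwTo $2$}{
  $\mathcal S\leftarrow\textsc{Schedule}(N^c[\overline Y])$\;
  \While{some cut arc has only its tail half in $Y$}{
    let $s$ be its twin source, and give $s$ the label $1$\;
    $\mathcal S\leftarrow\textsc{Front}(\mathcal S,s)$\;
    move the initial trail of $\mathcal S$ into $Y$\;
  }
  replace $N^c$ by its dual and $Y$ by $\overline Y$\;
}
rejoin the cut arcs and \Return $Y$\;
\end{algorithm}

\end{document}
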